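# Nonlinear instability of relativistic star clusters

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that linear instability implies nonlinear instability for a general class of compactly supported steady states of the spherically symmetric, asymptotically flat Einstein–Vlasov system. For states decreasing in the particle energy we obtain a variational criterion for nonlinear instability. We deduce that King models and polytropes, isotropic or anisotropic, are nonlinearly unstable at large central redshift. This answers a question of Hadžić, Lin and Rein. The proof adapts the scheme that Jang and Tice used for viscous Newtonian stars.

## 1. Introduction

### 1.1 The system

The metric is $-e^{2\mu}dt^2+e^{2\lambda}dr^2+r^2d\Omega^2$. A dot denotes $\partial_t$ and a prime denotes $\partial_r$. For $x,v\in\mathbb R^3$ put
$$r=|x|,\quad e_r=x/r,\quad w=v\cdot e_r,\quad L=|x\times v|^2,\quad \langle v\rangle=\sqrt{1+|v|^2},\quad \nu=w/\langle v\rangle,\quad \partial_w=e_r\cdot\nabla_v .$$
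All densities are invariant under simultaneous rotations of $x$ and $v$. For a density $g$ define
$$(\rho_g,j_g,p_g)=\int(1,\nu,\nu^2)\langle v\rangle g\,dv,\qquad m_g(r)=4\pi\int_0^rs^2\rho_g\,ds .$$
With $a=e^{\mu-\lambda}$ and $N=e^{\mu+\lambda}$, the Einstein–Vlasov system is
$$\partial_tf+V\cdot\nabla_{x,v}f=0,\qquad V=\Big(a\frac v{\langle v\rangle},\ -(\dot\lambda w+a\mu'\langle v\rangle)e_r\Big),\tag{1}$$
$$e^{-2\lambda}=1-\frac{2m_f}r,\qquad \mu'=e^{2\lambda}\Big(\frac{m_f}{r^2}+4\pi rp_f\Big),\qquad \mu(t,\infty)=0,\qquad \dot\lambda=-4\pi rNj_f,\tag{2}$$
$$a\big(\mu''+(\mu'-\lambda')(\mu'+1/r)\big)-\partial_t(\dot\lambda/a)=8\pi Np_T,\qquad p_T=\int\frac{|v|^2-w^2}{2\langle v\rangle}f\,dv.\tag{3}$$
Two direct consequences are
$$(\lambda+\mu)'=4\pi re^{2\lambda}(\rho_f+p_f),\qquad \partial_te^\lambda+\operatorname{div}(e^\lambda V)=0.\tag{4}$$

A *regular datum* is a nonnegative $f(0)\in C_c^1$ with $2m_{f(0)}<r$. We use the local theory of Rein and Rendall [RR, R1]. Every regular datum launches a unique classical solution of (1)–(3), with $f,\lambda,\mu,\mu',\dot\lambda$ and $V$ of class $C^1$. The solution can be continued as long as its $v$-support stays bounded.

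### 1.2 Previous results

Zel'dovich and Podurets [ZP] predicted in the 1960s that sufficiently relativistic star clusters are unstable. Simulations support this, for example [AR].

The rigorous results are linear. Hadžić and Rein [HR] proved linear stability at small central redshift. Hadžić, Lin and Rein [HLR] proved that isotropic states of large central redshift have a growing mode, and they established an exponential trichotomy. Günther, Rein and Straub [GRS] gave a Birman–Schwinger criterion for linear stability when the effective potential has a single well.

Nonlinear instability is posed as an open problem in [HLR, §1], where the unknown regularity of the growing modes is named as an obstacle. See also the review [R2].

Nonlinear instability is known for Newtonian fluid stars [JT, J, LW] and for relativistic hard-phase liquids [HM]. For the Einstein–Vlasov system, Eo [Eo] recently proved nonlinear phase mixing for a small amount of matter around a black hole. I know of no earlier proof of nonlinear instability for a self-gravitating steady state of (1)–(3).

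### 1.3 Results

A *steady state* $(f_0,\lambda_0,\mu_0)$ is a time-independent solution with $f_0\ge0$, $\lambda_0\in C^1(\mathbb R^3)$ and $\mu_0\in C^2(\mathbb R^3)$. Here (1) means that $f_0$ is constant along the flow $Z_0(t)$ of $V_0$. This flow preserves $L$ and the energy $E=e^{\mu_0}\langle v\rangle$.

We call the steady state *admissible* if $f_0$ is $\alpha$-Hölder for some $\alpha\in(0,1]$, has compact support in $\{E<1\}$, and satisfies
$$\operatorname*{ess\,sup}_x\int|\partial_wf_0|^q\,dv<\infty\quad\text{for some }q\in(1,2].$$

Let $E_0$ and $R$ be the maxima of $E$ and $r$ on $\operatorname{supp}f_0$. Fix $E_1\in(E_0,1)$. The set $K=\{E\le E_1\}$ is compact. Write $\|\cdot\|$ for the norm of $L^q(\mathbb R^6,e^{\lambda_0}dx\,dv)$, and let $X$ be the subspace of densities vanishing outside $K$.

The linearized equation, derived in §2, is $\partial_tg=Ag$ with $A=-V_0\cdot\nabla+B$ and
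$$Bg=N_0\Big[\Big((1+2r\mu_0')\frac{m_g}{r^2}+4\pi rp_g\Big)\langle v\rangle-4\pi rj_gw\Big]\partial_wf_0 .\tag{5}$$
The state is *linearly unstable* if $A$ has an eigenvalue with positive real part on the complexification of $X$. We show in §3 that there is then a largest such real part $\Lambda$, and that the spectral projection $\Pi$ for the eigenvalues on $\operatorname{Re}z=\Lambda$ has finite rank.

We measure closeness in a strong sense and escape in a weak sense:
$$D(f)=\|f-f_0\|_\infty+\Big(\max_{\operatorname{supp}f}E-E_0\Big)_+,\qquad \Delta(t)=\int_0^R\big(|\lambda(t)-\lambda_0|+|\mu(t)-\mu_0|\big)\,dr .$$

**Theorem 1.** *Let $f_0$ be admissible and linearly unstable. For every $c_0\in(0,1)$ and $\eta\in(0,\Lambda)$ there are $\delta,\theta,C>0$ with the following property. Let $f(0)$ be a regular datum, put $g=f-f_0$, and suppose that*
$$D(f(0))\le\delta,\qquad \varepsilon:=\|g(0)\|>0,\qquad \|\Pi g(0)\|\ge c_0\varepsilon .$$
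*Then the classical solution exists on an interval $[0,t_*]$ on which*
$$C^{-1}\varepsilon e^{(\Lambda-\eta)t}\le\|g(t)\|\le C\varepsilon e^{(\Lambda+\eta)t},\qquad D(f(t))\le D(f(0))+C\|g(t)\|^{\alpha/7},\tag{6}$$
*and at the final time*
$$\theta\le\|g(t_*)\|\le C,\qquad \Delta(t_*)\ge\theta .$$
*If $c_0$ is small enough, there are such data with $D(f(0))$ arbitrarily small.*

Thus the metric moves a fixed distance in time about $\Lambda^{-1}\log(1/\varepsilon)$, before any singularity can form. We assume no monotonicity, isotropy or single-well structure, and no regularity of the growing mode.

Call an admissible state *monotone* if $f_0=\varphi(E,L)$ and the following conditions hold:

- $\omega:=-\partial_E\varphi(E,L)$ is continuous and positive on $\Omega=\{f_0>0\}$. We set $\omega=0$ outside $\Omega$.
- $\partial_wf_0=-\omega e^{\mu_0}\nu$ in distributions.
- $\sup_x\int\omega^{q_1}dv<\infty$ for some $q_1>1$. We then take $q=2q_1/(q_1+1)$.

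Let $H$ be the space of densities in $L^2(\Omega,e^{\lambda_0}\omega^{-1}dx\,dv)$, and put $W=a_0(1+2r\mu_0')$. Define
$$Jg=-V_0\cdot\nabla g-4\pi r\,\omega e^{\mu_0}N_0\,(p_g-\nu j_g)\,w,\qquad Pg=-4\pi rN_0W^{1/2}j_g\in L^2(0,\infty).$$
The operator $J$ is skew-adjoint on $H$ (see §5).

**Theorem 2.** *A monotone state is linearly unstable if and only if $\|P\psi\|_{L^2}>\|J\psi\|_H$ for some $\psi\in\operatorname{dom}J$. In that case*
$$\Lambda^2=\max_{\psi\ne0}\frac{\|P\psi\|_{L^2}^2-\|J\psi\|_H^2}{\|\psi\|_H^2},$$
*and $\theta,t_*$ in Theorem 1 can be chosen so that also*
$$\int_0^R|\lambda(t_*)-\lambda_0|\,dr\ge\theta,\qquad \int|j_f(t_*)|\,dx\ge\theta.\tag{7}$$

Every steady state has $j=0$. So (7) says that the solution moves away from *all* steady states.

For the application, let $l\ge0$ and $0<k<l+3/2$. Let $\Phi$ be continuous, zero on $(-\infty,0]$, and comparable to $s^k$ as $s\downarrow0$. Assume that $\Phi\in C^1(0,1]$, that $\Phi'>0$ there, and that $\Phi'\in L^{q_1}(0,1)$ for some $q_1>1$. By Ramming and Rein [RaR], for each $\kappa>0$ there is a compactly supported steady state
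$$f_\kappa=\Phi(1-E/E_0)\,L^l,\qquad E_0<1,\qquad \ln E_0-\mu_0(0)=\kappa .$$
Its central redshift is $e^\kappa-1$. These states are admissible and monotone. They include the King model $\Phi(s)=(e^s-1)_+$ and the polytropes $\Phi(s)=s_+^k$.

**Theorem 3.** *For all sufficiently large $\kappa$, the state $f_\kappa$ is nonlinearly unstable, with the conclusions of Theorems 1 and 2.*

The case $l=0$ answers the question of [HLR]. The case $l>0$ goes beyond their linear theorem as well. We do not treat discontinuous profiles, and we do not determine the final fate of the solution.

### 1.4 Method

The scheme of Jang and Tice [JT] has two parts.

The first, following Guo and Tice [GT], freezes the growth rate where it obstructs the variational structure and then solves a scalar equation for it. This gives the fastest mode, together with an inequality showing that it is the fastest. We do this in §5. Guo and Lin [GL] used a related device for the Vlasov–Poisson system.

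The second is a bootstrap, going back to Guo and Strauss [GS]. Exponential growth of a weak norm controls the strong norms needed to continue the solution. In [JT] this rests on high-order energy estimates with viscous dissipation. Here there is no dissipation, $f_0$ need not be $C^1$, and the force is no smoother than the moments of $f$.

We replace the energy estimates by two bounds over a time step of length $T$:
$$D(f(T))\le D(f(0))+C_T\|g(0)\|^{\alpha/7},\qquad \|g(T)-e^{TA}g(0)\|\le3\|g(0)\| .$$
In the first, the coefficient of $D(f(0))$ is exactly $1$, so the increments can be summed. In the second, the error is not small, but its constant is independent of $T$. For large $T$ it is therefore negligible compared with $e^{\Lambda T}$. No derivative of $f$ or of a growing mode is ever estimated.

## 2. The weak norm controls the strong one

### 2.1 The perturbation equation

Let $g=f-f_0$. From (2),
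$$\mu'-\mu_0'=e^{2\lambda}\Big((1+2r\mu_0')\frac{m_g}{r^2}+4\pi rp_g\Big),\qquad \dot\lambda=-4\pi rNj_g .\tag{8}$$
Stationarity gives $\langle v\rangle^{-1}v\cdot\nabla_xf_0=\mu_0'\langle v\rangle\partial_wf_0$ in distributions. Hence
$$V\cdot\nabla f_0=-\big(a(\mu'-\mu_0')\langle v\rangle+\dot\lambda w\big)\partial_wf_0,$$
and we obtain the exact equation
$$\partial_tg+V\cdot\nabla g=(N/N_0)\,Bg .\tag{9}$$
Its linearization is $\partial_tg=Ag$.

For $g\in X$, the moments $\rho_g,j_g,p_g$ are bounded in $L^q(\mathbb R^3)$ by $C\|g\|$. Hölder's inequality gives
$$|m_g|/r^2\le Cr^{1-3/q}\|\rho_g\|_{L^q},\qquad\text{where } r^{1-3/q}\in L^q_{\rm loc}(\mathbb R^3).\tag{10}$$
So $B$ is bounded on $X$. By (4), $U_0(t)g=g\circ Z_0(-t)$ is a strongly continuous group of isometries. Therefore $A$ generates a group $e^{tA}$ on $X$.

Let $Z(s,t)$ be the flow of $V$ from time $t$ to time $s$, and put $U(t,s)h=h\circ Z(s,t)$. By (4), $U(t,s)$ is an isometry from $L^q(e^{\lambda(s)})$ to $L^q(e^{\lambda(t)})$. Since $V$ is $C^1$, equation (9) gives
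$$g(t)=U(t,0)g(0)+\int_0^tU(t,s)\frac{N(s)}{N_0}Bg(s)\,ds .\tag{11}$$

### 2.2 One time step

Put $\beta=\alpha/7$.

**Lemma 4.** *For each $T>0$ there are $\delta_T,C_T>0$ such that every regular datum with $D(f(0))\le\delta_T$ has a classical solution on $[0,T]$. On this interval $g(t)\in X$ and*
$$C_T^{-1}\|g(0)\|\le\|g(t)\|\le C_T\|g(0)\|,\qquad D(f(t))\le D(f(0))+C_T\|g(0)\|^\beta .\tag{12}$$

*Proof.* Fix $\delta_0\in(0,E_1-E_0)$ so small that $D(f)\le\delta_0$ keeps $2m_f/r$ uniformly below $1$. We work on an interval $[0,t_1]\subset[0,T]$ on which the solution exists and $D\le\delta_0$. There $\operatorname{supp}f\subset K$, and (2) and (4) give
$$|\lambda|+|\mu|+p_T+(1+r^{-1})\big(|\lambda'|+|\mu'|+|\dot\lambda|\big)\le C.\tag{13}$$
Gronwall's inequality in (11), used forward and backward in time, gives the first part of (12).

Fix a cube $Q\supset K$. Characteristics of $V$ or $V_0$ that meet $Q$ during $[0,t_1]$ stay in a larger cube $Q'$ depending only on $T$.

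*Step 1: the fields.* We have $|\lambda-\lambda_0|\le C|m_g|/r$. Integrating the first identity in (4) from infinity gives
$$|\lambda-\lambda_0|+|\mu-\mu_0|\le C\min\big(\|g\|_\infty,\ \|g\|_{L^1}/r\big).\tag{14}$$
Together with (8), and because $r^{-2}\in L^1_{\rm loc}(\mathbb R^3)$, this yields
$$\|V-V_0\|_{L^\infty(Q')}\le C_T\|g\|_\infty,\qquad \|V-V_0\|_{L^1(Q')}\le C_T\|g\|_{L^1}\le C_T\|g(0)\| .\tag{15}$$

*Step 2: the maps $Z(s,t)$ are $C_T$-Lipschitz on $Q$.* This is the geodesic deviation argument of [RR]. Take a characteristic with $L\ne0$, which avoids the centre. Let $(\xi,\zeta)$ be a variation of $(x,v)$ along it. By (13),
$$\frac{d\xi}{dt}=O(|\xi|+|\zeta|),\qquad \frac{d\zeta}{dt}=-(\dot\lambda'w+a\mu''\langle v\rangle)(e_r\cdot\xi)e_r+O(|\xi|+|\zeta|).$$
Put $\tilde\zeta=\zeta+\langle v\rangle(\dot\lambda/a)(e_r\cdot\xi)e_r$. Since $dr/dt=aw/\langle v\rangle$, the terms containing $\dot\lambda'$ cancel, and
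$$\frac{d\tilde\zeta}{dt}=\langle v\rangle\big(\partial_t(\dot\lambda/a)-a\mu''\big)(e_r\cdot\xi)e_r+O(|\xi|+|\tilde\zeta|).$$
The coefficient is bounded by (3) and (13). Gronwall's inequality bounds $\nabla Z$ where $L\neq0$, and hence everywhere on $Q$ by continuity.

*Step 3: comparison of the flows.* Since $V_0$ is Lipschitz on $Q'$,
$$|Z(s,t)z-Z_0(s-t)z|\le C_T\int_0^{t_1}|V-V_0|(\tau,Z(\tau,t)z)\,d\tau .$$
Integrate over $z\in Q$. The Jacobians are bounded above and below by (4), so (15) bounds the $L^1(Q)$ norm of the left side by $C_T\|g(0)\|$.

The left side is also $C_T$-Lipschitz in $z$, by Step 2. If its maximum is $h$, it is at least $h/2$ on a set of measure at least $c_Th^6$. Therefore
$$\sup_Q|Z(s,t)-Z_0(s-t)|\le C_T\|g(0)\|^{1/7}.\tag{16}$$

*Step 4: conclusion.* For $z\in K$,
$$g(t,z)=g(0,Z(0,t)z)+f_0(Z(0,t)z)-f_0(Z_0(-t)z).$$
Thus $\|g(t)\|_\infty\le\|g(0)\|_\infty+C_T\|g(0)\|^\beta$. Since $Z_0$ preserves $E$, (16) also gives $E(Z(t,0)z)\le E(z)+C_T\|g(0)\|^{1/7}$ on $\operatorname{supp}f(0)$. This proves (12) on $[0,t_1]$.

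Finally, $\|g(0)\|\le CD(f(0))$. For small $\delta_T$ we therefore get $D(f(t))\le\delta_0/2$ on $[0,t_1]$. Continuity and the continuation criterion extend the solution and the estimates to $[0,T]$. ∎

## 3. Compactness and the linear flow

We need a one-dimensional case of the limiting averaging lemma of Perthame and Souganidis [PS]. We include a proof.

**Lemma 5.** *Let $F_n,G_n^0,G_n^1,G_n^2$ be bounded in $L^q(\mathbb R^3_{t,y,\nu})$ and supported in a fixed compact set. Suppose that $G_n^2\to0$ in $L^q$ and*
$$(\partial_t+\nu\partial_y)F_n=G_n^0+\partial_\nu G_n^1+\partial_yG_n^2 .$$
*Then for each $\chi\in C_c^\infty(\mathbb R)$ the sequence $\int\chi(\nu)F_n\,d\nu$ is relatively compact in $L^q(\mathbb R^2)$.*

*Proof.* For $h\in(0,1)$ the operator $\partial_t+(\nu-ih)\partial_y$ is elliptic. Its fundamental solution $k_\nu$ is a Cauchy kernel, homogeneous of degree $-1$ and smooth in $\nu$. The operator $-ih\,\partial_yk_\nu*$ has symbol
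$$\frac{h\xi}{h\xi+i(\tau+\nu\xi)} .$$
A linear change of frequency variables turns this into $\xi/(\xi+i\tau)$. So its norm on $L^s$, $1<s<\infty$, is finite and independent of $h$ and $\nu$.

Define $I_hF=-ih\int\chi\,\partial_yk_\nu*F\,d\nu$. The squared modulus of the symbol has $\nu$-integral $\pi h$, so $I_h$ has norm $O(h^{1/2})$ on $L^2$. By interpolation, its norm on $L^q$ tends to $0$ with $h$.

Convolving the equation with $k_\nu$ and integrating by parts in $\nu$ gives
$$\int\chi F_n\,d\nu=I_hF_n+\frac ihI_hG_n^2+\int\big(\chi k_\nu*G_n^0-\partial_\nu(\chi k_\nu)*G_n^1\big)\,d\nu .$$
For fixed $h$, the second term tends to zero and the third is bounded in $W^{1,q}_{\rm loc}$. The first is small with $h$, uniformly in $n$. Rellich's theorem finishes the proof. ∎

**Lemma 6.** *Let $V_n=V_0$ for all $n$, or let $V_n$ come from classical solutions with $\sup_{[0,T]}D(f_n)\to0$. Suppose that $h_n$ and $(\partial_t+V_n\cdot\nabla)h_n$ are bounded in $L^\infty(0,T;X)$. Then $Bh_n$ is relatively compact in $L^q(0,T;X)$.*

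*Proof.* Take a cutoff $\zeta(t,r)\in C_c^\infty((0,T)\times(0,\infty))$ and put $H_n=\zeta\langle v\rangle h_n$. By (4) and (13), $\operatorname{div}V_n$ is bounded. Hence $\partial_tH_n+\operatorname{div}(V_nH_n)$ is bounded in $L^q$.

Let $y(r)=\int_0^rds/a_0(s)$, and push this equation forward under $\varpi(x,v)=(y,\nu)$. The image of Lebesgue measure on $K$ has bounded density, because $\partial_w\nu\ge c>0$ on $K$. So $\varpi_*$ is bounded on $L^q$.

We have $V_n\cdot\nabla y=(a_n/a_0)\nu$, and $V_n\cdot\nabla\nu$ is bounded on the support of $H_n$. Thus $F_n=\varpi_*H_n$ satisfies the hypotheses of Lemma 5, with
$$G_n^1=-\varpi_*(H_nV_n\cdot\nabla\nu),\qquad G_n^2=\varpi_*\big((1-a_n/a_0)\nu H_n\big)\to0 .$$
The integrals of $F_n$ against $1,\nu,\nu^2$ are $4\pi r^2a_0\zeta$ times $\rho_{h_n},j_{h_n},p_{h_n}$. Consequently $B(\zeta h_n)$ is relatively compact.

It remains to remove the cutoff. Short time intervals contribute uniformly little, by the $L^\infty$ bound in time. The operator $g\mapsto B(1_{r<\epsilon}g)$ also has norm tending to $0$ with $\epsilon$. For the terms $rp_g$ and $rj_g$ in (5) this is immediate. For the mass term it follows from the bound $Cr^{-2}\min(r,\epsilon)^{3-3/q}\|g\|$, using (10) and dominated convergence. ∎

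Apply Lemma 6 to $h_n(t)=e^{tA}h_n(0)$, with $h_n(0)$ bounded in $X$. Duhamel's formula then shows that $e^{TA}-U_0(T)$ is compact. So the essential growth bound of $e^{tA}$ is at most $0$.

By [EN, Cor. IV.2.11 and Thm. V.3.1], the spectrum of $A$ in each half-plane $\operatorname{Re}z\ge\gamma>0$ consists of finitely many eigenvalues of finite algebraic multiplicity. On the complementary spectral subspace, the group is $O(e^{\gamma t})$ for $t\geq0$.

In the unstable case, $\Lambda$ and the real finite-rank projection $\Pi$ are therefore well defined. There are $\gamma\in(0,\Lambda)$ and $k_0\ge0$ such that, for $t\ge0$,
$$\|e^{tA}(1-\Pi)\|\le Ce^{\gamma t},\qquad \frac{e^{\Lambda t}}{C(1+t)^{k_0}}\|\Pi g\|\le\|e^{tA}\Pi g\|\le C(1+t)^{k_0}e^{\Lambda t}\|\Pi g\| .\tag{17}$$

On a $Z_0$-invariant set where $\partial_wf_0=0$, the group $e^{tA}$ acts as the isometric group $U_0(t)$. Hence generalized eigenfunctions with $\operatorname{Re}z>0$ vanish on every such set.

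## 4. Proof of Theorem 1

**Proposition 7.** *For each $T>0$, after decreasing $\delta_T$, there is $c_T>0$ such that every solution with $D(f(0))\le\delta_T$ has the following properties.*

*(a) $\|g(T)-e^{TA}g(0)\|\le3\|g(0)\|$.*

*(b) If $\|g(T)\|\ge2\|g(0)\|$, then $\max_{[0,T]}\Delta\ge c_T\|g(0)\|$.*

*Proof.* The case $g(0)=0$ follows from Lemma 4. Consider any sequence of solutions with $D(f_n(0))\to0$ and $\varepsilon_n=\|g_n(0)\|>0$. Put
$$h_n=g_n/\varepsilon_n,\qquad \tilde h_n(t)=e^{tA}h_n(0).$$
By Lemma 4, both sequences are bounded in $L^\infty(0,T;X)$, and $\sup_{[0,T]}D(f_n)\to0$.

Pass to a subsequence with $h_n(0)\rightharpoonup h^0$ in $X$ and $h_n\rightharpoonup h$ in $L^q(0,T;X)$. By (9) and Lemma 6,
$$Bh_n\to Bh,\qquad B\tilde h_n\to Be^{tA}h^0\qquad\text{strongly in }L^q(0,T;X).$$

By (8) and (14), $\lambda_n\to\lambda_0$ and $N_n\to N_0$ uniformly, and the flows converge locally uniformly. Hence $U_n(t,s)\to U_0(t-s)$ strongly, and the operator norms are at most $1+o(1)$, uniformly in $s$ and $t$. The adjoints with respect to Lebesgue measure are $e^{\lambda_n(s)}U_n(s,t)e^{-\lambda_n(t)}$, so they also converge strongly.

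We may therefore pass to the weak limit in (11):
$$h(t)=U_0(t)h^0+\int_0^tU_0(t-s)Bh(s)\,ds .$$
Thus $h(t)=e^{tA}h^0$. It follows that the Duhamel integrals for $h_n(T)$ and $\tilde h_n(T)$ converge *strongly to the same limit*. Hence
$$\|h_n(T)-\tilde h_n(T)\|\le\|U_n(T,0)h_n(0)\|+\|U_0(T)h_n(0)\|+o(1)\le2+o(1).$$
This excludes a sequence of counterexamples to (a).

If (b) fails, there is a sequence as above with $\|h_n(T)\|\ge2$ and $\max\Delta_n=o(\varepsilon_n)$. Then $(\mu_n-\mu_0)'/\varepsilon_n$ and $\partial_t(\lambda_n-\lambda_0)/\varepsilon_n$ tend to zero in distributions on $(0,T)\times(0,R)$.

Passing to the limit in (8) shows that the bracket in (5), evaluated at $h$, vanishes for $r<R$. Thus $Bh=0$, and the Duhamel integral tends strongly to zero. Then $\|h_n(T)\|\le1+o(1)$, a contradiction. ∎

*Proof of Theorem 1.* For a step length $T$ to be chosen, write
$$\varepsilon_n=\|g(nT)\|,\qquad x_n=\|\Pi g(nT)\|,\qquad y_n=\|(1-\Pi)g(nT)\| .$$
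Put $M=1+1/c_0$, so that $y_0\le Mx_0$.

*One step.* Suppose that $D(f(nT))\le\delta_T$ and $y_n\le Mx_n$. Then $x_n/\|\Pi\|\le\varepsilon_n\le(1+M)x_n$. Proposition 7(a) and (17) give
$$\Big(\frac{e^{\Lambda T}}{C(1+T)^{k_0}}-C\Big)x_n\le x_{n+1}\le C(1+T)^{k_0}e^{\Lambda T}x_n,\qquad y_{n+1}\le Ce^{\gamma T}x_n,$$
with $C$ *independent of $T$*. Given any $\iota\in(0,1]$, we can therefore fix $T$ so large that
$$y_{n+1}\le\iota x_{n+1},\qquad \max\big(2,e^{(\Lambda-\eta)T}\big)\varepsilon_n\le\varepsilon_{n+1}\le e^{(\Lambda+\eta)T}\varepsilon_n .\tag{18}$$
In particular, the condition $y_n\le Mx_n$ is reproduced.

*The bootstrap.* Suppose that the steps up to time $nT$ have been made. Since the $\varepsilon_i$ at least double at each step, (12) gives
$$D(f(nT))\le D(f(0))+C_T\sum_{i<n}\varepsilon_i^\beta\le D(f(0))+C_T'\varepsilon_n^\beta .\tag{19}$$
Choose $\theta_1>0$ with $C_T'\theta_1^\beta\le\delta_T/2$. Then choose $\delta\le\delta_T/2$ so small that $\varepsilon_0<\theta_1$.

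As long as $\varepsilon_n<\theta_1$, (19) gives $D(f(nT))\le\delta_T$, so the next step can be made. There is thus a first $n_*\ge1$ with $\varepsilon_{n_*}\ge\theta_1$, and the solution exists on $[0,n_*T]$. On this interval, (6) follows from (12), (18) and (19).

On the last step, $\|g(t)\|$ is comparable to $\theta_1$ by (12). Proposition 7(b) gives a time $t_*$ in that step with $\Delta(t_*)\ge c_T\theta_1/C_T$.

*Existence of data.* Functions in the range of $\Pi$ vanish for $E>E_0$, and $\{E=E_0\}$ is a null set. By density, there is a nonnegative symmetric $g_1\in C_c^\infty(\{E<E_0\})$ with $\Pi g_1\ne0$.

If $f_0\in C^1$, take $f(0)=f_0+\epsilon g_1$. This perturbation is small in every $C^k$ norm. Otherwise, first replace $f_0$ by a symmetric mollification $\tilde f_0$ with $D(\tilde f_0)\le\epsilon^2$. In both cases $D(f(0))\to0$ and $\|\Pi g(0)\|/\|g(0)\|\to\|\Pi g_1\|/\|g_1\|>0$ as $\epsilon\to0$. ∎

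## 5. The variational criterion: proof of Theorem 2

In Steps 1–3, unmarked norms are those of $H$ and $L^2(0,\infty)$. The operator structure in Step 1 comes from [HLR, GRS], and the splitting by parity goes back to Antonov.

**Step 1: structure.** The group $U_0$ is unitary on $H$. The symmetric functions in $C_c^1(\Omega)$ are dense and invariant, so they form a core for its generator.

By the Cauchy–Schwarz inequality, the moments map $H$ boundedly into $L^2(\mathbb R^3)$. The second term of $J$ is therefore bounded. Its bilinear form,
$$-4\pi\int rN_0^2\,(p_gj_h-j_gp_h)\,dx,$$
is skew. So $J$ is skew-adjoint, with the same core. The operator $P$ is bounded.

Define $S:H\to L^2(0,\infty)$ by $Sg=W^{1/2}e^{2\lambda_0}m_g/r$. We have $|m_g|\le C\min(r,R)^{3/2}\|g\|$, so $S$ is compact by dominated convergence. One computes $P^*u=-\omega e^{\mu_0}W^{1/2}uw/r$. Comparison with (5) gives
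$$A=J+P^*S\quad\text{on }H.$$

Integration by parts in $v$ gives
$$\int\omega w^2\,dv=-e^{-\mu_0}\int w\langle v\rangle\partial_wf_0\,dv=e^{-\mu_0}(\rho_0+p_0).\tag{20}$$
For $g$ in the core, (20) and (4) yield
$$\rho_{Jg}=-a_0\big(r^{-2}(r^2j_g)'+2\mu_0'j_g\big)+a_0(\lambda_0+\mu_0)'j_g=-r^{-2}(r^2a_0j_g)' .$$
Integrating in $r$, we obtain $SJ=P$ on $\operatorname{dom}J$.

Write $g_\pm$ for the even and odd parts of $g$ in $v$. Both $J$ and $A$ exchange the parities. The operator $S$ vanishes on odd functions, and $P$ vanishes on even ones. Hence $SP^*=0$, and on odd functions $A^2=J^2+P^*P$ is symmetric.

**Step 2: freezing the growth rate.** For $s>0$ define
$$\mathcal M(s)=S(s-J)^{-1}P^*=P(s^2-J^2)^{-1}P^* .$$
The equality follows from $(s-J)^{-1}=(s+J)(s^2-J^2)^{-1}$, parity, and $SJ=P$. Thus $\mathcal M(s)$ is compact, self-adjoint, nonnegative and continuous in $s$, with
$$\|\mathcal M(s)\|=\sup_{0\ne\psi\in\operatorname{dom}J}\frac{\|P\psi\|^2}{s^2\|\psi\|^2+\|J\psi\|^2}.$$

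Suppose that $\|P\psi\|>\|J\psi\|$ for some $\psi$. Then $\|\mathcal M(s)\|$ exceeds $1$ for small $s$ and tends to $0$ as $s\to\infty$. So $\|\mathcal M(s_0)\|=1$ for some $s_0>0$.

By compactness there is $u\ne0$ with $\mathcal M(s_0)u=u$. The function $g=(s_0-J)^{-1}P^*u$ satisfies $Sg=u$ and $Ag=s_0g$, so it is a growing mode. Moreover,
$$\|P\psi\|^2-\|J\psi\|^2\le s_0^2\|\psi\|^2\qquad\text{for all }\psi\in\operatorname{dom}J.\tag{21}$$

**Step 3: maximality.** Conversely, let $Ag=zg$ in $H$, with $g\ne0$ and $\operatorname{Re}z>0$. Since $zg_+=Jg_-$, we have $g_-\ne0$. Pairing $A^2g_-=z^2g_-$ with $g_-$ gives
$$z^2\|g_-\|^2=\|Pg_-\|^2-\|Jg_-\|^2.\tag{22}$$
So $z$ is real, and the criterion holds with $\psi=g_-$. By (21), $z\le s_0$. Taking $z=s_0$ shows that equality is attained in (21).

There are no Jordan chains. Indeed, if $(A-z)h=g$, then $(A^2-z^2)h_-=2zg_-$. Pairing with $g_-$ and using symmetry would give $g_-=0$.

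**Step 4: passage to $X$.** By Hölder's inequality and the choice of $q$, the space $H$ embeds continuously and densely in the subspace $X_\Omega\subset X$ of functions vanishing outside $\Omega$.

On $H$, the operator $A$ is a compact perturbation of $J$, so its spectrum in $\operatorname{Re}z>0$ is discrete. The groups on $H$ and on $X$ agree on $H$, since they solve the same Duhamel equation. By analytic continuation, the resolvents and the Riesz projections in this half-plane also agree on $H$.

Each such projection on $X$ has finite rank and range in $X_\Omega$, by §3. Its range therefore equals the image of the dense subspace $H$. So the unstable generalized eigenspaces in $H$ and in $X$ coincide. This proves the criterion, and it shows that $\Lambda=s_0$ and $\operatorname{ran}\Pi=\ker(A-\Lambda)$.

**Step 5: proof of (7).** Let $0\ne g\in\operatorname{ran}\Pi$. By (22), $j_g\ne0$. Also $\Lambda Sg=SAg=Pg$, which says $\Lambda m_g=-4\pi r^2a_0j_g$. So the bounded maps
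$$X\ni g\mapsto j_g\in L^1(\mathbb R^3),\qquad X\ni g\mapsto m_g\in L^1(0,R)$$
are injective on the finite-dimensional space $\operatorname{ran}\Pi$, and hence bounded below there.

Choose $\iota$ small in (18), and take $t_*=n_*T$. Then both $L^1$ norms, evaluated at $g(t_*)$, are at least $cx_{n_*}-Cy_{n_*}\ge c'\theta_1$. Since $|\lambda-\lambda_0|\ge c|m_g|$ on $(0,R)$, this gives (7). ∎

## 6. Large redshift: proof of Theorem 3

We verify the criterion of Theorem 2. As in [HLR], the idea is to find an annulus on which the state is almost massless and self-similar. Put
$$d=2l+3\ge3,\qquad Y=\ln E_0-\mu_0 .$$
The function $Y$ is decreasing, and $Y(0)=\kappa$.

At fixed $x$, the factor $L^l$ gives $c=w/|v|$ a density proportional to $(1-c^2)^l$ on $[-1,1]$. Its second and fourth moments are
$$\frac1d\qquad\text{and}\qquad\frac3{d(d+2)}.\tag{23}$$

**Step 1: the self-similar annulus.** Rescaling $v$ by $e^Y$ gives
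$$(\rho_0,p_0)=r^{d-3}e^{(d+1)Y}\big(G_1(e^{-Y}),G_2(e^{-Y})\big).$$
The functions $G_i$ are bounded, continuous on $[0,\infty)$, and independent of $\kappa$. By (23), $G_1(0)=d\,G_2(0)>0$. Define
$$u=\frac{m_0}r,\qquad z=4\pi G_1(0)r^{d-1}e^{(d+1)Y},\qquad s=r\mu_0',\qquad n=r(\lambda_0+\mu_0)' .$$
Equations (2) and (4) give
$$ru'=4\pi r^2\rho_0-u,\quad rz'=z\big(d-1-(d+1)s\big),\quad s=\frac{u+4\pi r^2p_0}{1-2u},\quad n=\frac{4\pi r^2(\rho_0+p_0)}{1-2u}.$$

As $Y\to\infty$, we have $4\pi r^2\rho_0=z(1+o(1))$ and $4\pi r^2p_0=(z/d)(1+o(1))$. In a logarithmic radial variable $\tau$, the limiting system is
$$u_\tau=z-u,\qquad z_\tau=-z\,\frac{(3d-1)(u-u_*)+(1+1/d)(z-u_*)}{1-2u},\qquad u_*=\frac{d(d-1)}{3d^2+1}.\tag{24}$$
The function
$$\mathcal V=z-u_*\ln z+(3d-1)\int_{u_*}^u\frac{\sigma-u_*}{1-2\sigma}\,d\sigma$$
has compact sublevel sets in $\mathcal O=\{u<1/2,\ z>0\}$. Along (24),
$$\mathcal V_\tau=-\frac{(3d-1)(u-u_*)^2+(1+1/d)(z-u_*)^2}{1-2u}.$$
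So solutions of (24) converge to $(u_*,u_*)$, uniformly for initial values in compact subsets of $\mathcal O$. At this equilibrium $s=n=(d-1)/(d+1)$.

Fix a small $z_0>0$, and define $r_\kappa$ by $4\pi G_1(0)r_\kappa^{d-1}e^{(d+1)\kappa}=z_0$. Then $r_\kappa\to0$ as $\kappa\to\infty$. Since $Y\le\kappa$, for $r\le r_\kappa$ we have
$$z+u+s\le Cz_0(r/r_\kappa)^{d-1},\qquad\text{and hence}\qquad \kappa-Y(r_\kappa)\le Cz_0 .$$
Thus $(u,z)(r_\kappa)$ lies in a compact subset of $\mathcal O$ independent of $\kappa$.

Set $\tau=\ln(r/r_\kappa)$. On a bounded $\tau$-interval, and as long as $z$ is bounded below, the definition of $z$ shows that $Y\to\infty$ uniformly as $\kappa\to\infty$. By Gronwall's inequality, the exact solution therefore stays within $o(1)$ of a solution of (24) on each fixed interval $[0,\tau_1]$.

Now fix a length $\ell$. Take first $\tau_0$ large and then $\kappa$ large. On $[\tau_0,\tau_0+\ell]$ we obtain, uniformly,
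$$Y\to\infty,\qquad s,n\to\frac{d-1}{d+1},\qquad 4\pi r^2(\rho_0+p_0)\to(1+1/d)u_*>0.\tag{25}$$

**Step 2: the test function.** Let $\chi(\tau)$ be the translate by $\tau_0$ of a fixed function in $C_c^\infty(0,\ell)$. Put
$$\psi=\omega\,b(r)\,w,\qquad b=(r/a_0)^{1/2}\chi .$$
The weight $\omega$ is integrable and invariant under $Z_0$, and $bw$ is $C^1$. Hence $\psi\in\operatorname{dom}J$.

We have $p_\psi=0$, and $j_\psi=be^{-\mu_0}(\rho_0+p_0)$ by (20). A direct calculation gives
$$J\psi=-\frac{\omega a_0\langle v\rangle}r\Big[\big(rb'-(1+n)b\big)\nu^2+b\Big(\frac{|v|^2}{\langle v\rangle^2}-s\Big)\Big].$$
Since $ra_0'/a_0=2s-n$, the bracket equals $(r/a_0)^{1/2}\Theta$, where
$$\Theta=\Big(\chi_\tau-\frac{1+n+2s}2\chi\Big)\nu^2+\Big(\frac{|v|^2}{\langle v\rangle^2}-s\Big)\chi .$$
Let $\mathbb E$ denote the average at fixed $x$ with respect to $\omega\langle v\rangle^2dv$. Using (20) again, we get the exact formula
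$$\|J\psi\|_H^2-\|P\psi\|_{L^2}^2=\int4\pi r^2(\rho_0+p_0)\Big\{\frac{\mathbb E\,\Theta^2}{\mathbb E\,\nu^2}-(1+2s)n\chi^2\Big\}\,d\tau .\tag{26}$$

Under $\mathbb E$, the direction of $v$ is independent of $|v|$ and has the moments (23). The variable $\sigma=E/E_0$ has density proportional to
$$\Phi'(1-\sigma)\,\sigma^3\,(\sigma^2-e^{-2Y})_+^{l+1/2}\quad\text{on }(0,1).$$
This converges in $L^1$ to a nonzero function as $Y\to\infty$. Therefore $|v|^2/\langle v\rangle^2=1-e^{-2Y}/\sigma^2$ tends to $1$ in probability.

By (23) and (25), the expression in braces in (26) converges uniformly to
$$\frac{3\mathcal A^2}{d+2}+2\mathcal A\mathcal B+d\,\mathcal B^2-\frac{(3d-1)(d-1)}{(d+1)^2}\chi^2,\qquad \mathcal A=\chi_\tau-\frac{2d-1}{d+1}\chi,\quad \mathcal B=\frac{2\chi}{d+1}.$$
Since $\int\chi\chi_\tau\,d\tau=0$, the right side of (26) converges to a positive multiple of
$$\int\big(\chi_\tau^2-c_d\chi^2\big)\,d\tau,\qquad c_d=\frac{d^3-2d^2+3d-3}{(d+1)^2}.$$

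For $d\ge3$ we have $c_d>0$. Choose $\ell>\pi/\sqrt{c_d}$, and choose $\chi$ so that this integral is negative. Then take $\tau_0$ large. For all sufficiently large $\kappa$ we obtain $\|P\psi\|_{L^2}>\|J\psi\|_H$. Theorems 2 and 1 now apply. ∎
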